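\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\cC}{\mathcal{C}}

\title[Nowhere $C^2$ horocycles]{Nowhere $C^2$ horocycles on closed surfaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Busemann functions of a closed manifold without conjugate points are of class $C^{1,1}$, and of class $C^2$ when the curvature is non-positive. We show that they need not be $C^2$ in general. Every closed orientable surface of genus at least two carries a smooth metric without conjugate points whose generic horocycle contains no $C^2$ arc.
\end{abstract}

\maketitle

\section{Introduction}

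Let $(M,g)$ be a closed Riemannian manifold without conjugate points, with universal cover $\wM$. A geodesic ray $\gamma$ in $\wM$ defines a Busemann function
\[
b(p)=\lim_{T\to+\infty} d(p,\gamma(T))-T,
\]
whose level sets are called horospheres, or horocycles on a surface. The basic facts about their regularity are the following.

\begin{theorem}[\cite{Pes77,Kni86,HI77,Esc77}]\label{thm:old}
The function $b$ is of class $C^{1,1}$. It is of class $C^2$ if the curvature is non-positive, and more generally if there are no focal points.
\end{theorem}

To our knowledge, it has remained undecided whether the second assertion needs any additional hypothesis. We show that it does. On a surface of genus at least two, $b$ depends, up to a constant, only on the endpoint $\xi$ of $\gamma$ in the circle at infinity $\partial\wM$, and we write $b=b_\xi$.

\begin{theorem}\label{thm:new}
Every closed orientable surface $M$ of genus at least two has a $C^\infty$ metric without conjugate points with the following property. For all $\xi$ in a residual subset of $\partial \wM$, the function $b_\xi$ is $C^2$ on no non-empty open set. Equivalently, no arc of a horocycle centered at $\xi$ is $C^2$.
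\end{theorem}

The closest earlier result is the example of Ballmann, Brin and Burns \cite{BBB87}, a closed surface without conjugate points whose Green bundles are discontinuous on the unit tangent bundle $T^1M$. Such a discontinuity may come from comparing different horocycles, and does not prevent each of them from being $C^2$. Here the stable Green bundle is discontinuous on every arc of a single horocycle.

\begin{remark}
A ray in $\wM\times\{0\}\subset\wM\times\R^{n-2}$ has Busemann function $(p,z)\mapsto b_\xi(p)$. Products with flat tori therefore give closed examples with nowhere $C^2$ Busemann functions in every dimension $n\geq 2$.
\end{remark}

To describe the main step, we recall Green's functions $s\leq u$ on $T^1M$. The numbers $s(v)$ and $u(v)$ are the logarithmic derivatives at $v$ of the stable and unstable Jacobi fields. For a hyperbolic closed orbit $c$ of the geodesic flow, we denote by $W^s(c)$ and $W^u(c)$ its weak stable and unstable manifolds. A vector of $W^s(c)\cap W^u(c)\setminus c$ is called homoclinic.

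\begin{proposition}\label{prop:move}
There is a non-empty class $\cC$ of $C^\infty$ metrics without conjugate points on $M$, all equal near a hyperbolic closed geodesic $c$, with the following property. If $g\in\cC$ and $v$ is homoclinic to $c$, there are $g_n\in\cC$ and vectors $v_n$ such that $g_n\to g$ in $C^\infty$, $v_n\to v$, and
\[
s_{g_n}(v_n)=u_{g_n}(v_n)\longrightarrow u_g(v).
\]
\end{proposition}

Thus an arbitrarily small perturbation creates a narrow peak of definite height in the curvature of a horocycle. A Baire argument then makes these peaks accumulate.

Each metric of $\cC$ has an orbit along which $s=u$, and the proposition reroutes this orbit so that it passes near $v$. The difficulty is that a typical perturbation of such a metric has conjugate points. We avoid them by letting the new orbit wait for a long time near $c$. A resonant term $y^2\log(1/|y|)$ then makes $u$ very convex across the orbit, and this protects all the neighboring geodesics.

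That term is the classical obstruction of Anosov to the $C^2$ regularity of the weak foliations; see Hurder and Katok \cite{HK90}. Our starting metric follows the idea of \cite{BBB87}, which is to focus critically along a heteroclinic geodesic. Lemma \ref{lem:jets} is a variant of the perturbation theorem of Klingenberg and Takens \cite{KT72}. For cubic tangencies on the boundary of hyperbolic surface diffeomorphisms, see \cite{BDV98}.

\section{Proof}

Let $\phi_\tau$ be the geodesic flow and $K$ the curvature. If $J$ is a normal Jacobi field, then $a=\dot J/J$ solves the Riccati equation
\begin{equation}\label{eq:ric}\tag{$*$}
\dot a+a^2+K=0.
\end{equation}
For $\tau\geq0$, let $\Phi_\tau(v,a)$ be the value at time $\tau$ of the solution along the orbit of $v$ with initial value $a$. We set it to $-\infty$ after a blow-up. It is non-decreasing in $a$, and at most $\max(a,k)$ if $K\geq-k^2$.

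On a surface transverse to the flow, a value of $a$ is the same thing as a non-vertical tangent line, and $\Phi$ is the action of Poincar\'e maps on such lines. We use this to \emph{transport} functions, or line fields, from one transversal to another.

Suppose there are no conjugate points. Let $u_T(v)$ and $s_T(v)$ be the values of $\dot J/J$ at time $0$ when $J(-T)=0$ and $J(T)=0$, respectively. By Green \cite{Gre58} (see also \cite{Ebe73}), $u_T$ decreases to $u$ and $s_T$ increases to $s$. Both limits solve \eqref{eq:ric}, $-k\leq s\leq u\leq k$, and $s(v)=-u(-v)$. If $J$ does not vanish on $[-T,0]$, constancy of the Wronskian gives
\begin{equation}\label{eq:wronski}
u_T(v)-\frac{\dot J(0)}{J(0)}=\Big(J(0)^2\int_{-T}^0J^{-2}\,d\tau\Big)^{-1}.
\end{equation}
In particular, on the unstable manifold of a hyperbolic closed orbit, $u$ is the line tangent to that manifold.

\subsection{Barriers}

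A bounded function $U$ on a set $E\subset T^1M$ is a \emph{subsolution} if
\[
\Phi_\tau(v,U(v))\geq U(\phi_\tau v)\quad\text{whenever }\phi_{[0,\tau]}v\subset E.
\]
No continuity is required, and it suffices to check the inequality on short segments. A \emph{barrier} is a subsolution with $U(-v)=-U(v)$.

If there is a barrier $U$ on $T^1M$, then \eqref{eq:ric} has a solution on every compact segment. Hence there are no conjugate points, and $U\leq u$ by \eqref{eq:wronski}.

We will also use time reversal. If the solution starting at $a$ ends at a value $\geq b$, then on the reversed segment the solution starting at $-b$ ends at a value $\geq-a$. This follows from the ordering of solutions, since in backward time they can only blow up to $+\infty$.

\begin{lemma}\label{lem:raise}
Let $U$ be a barrier on $E=-E$, and let $N\subset E$ be compact with $N\cap-N=\emptyset$. There is a barrier $U^N$ on $E$ which equals $U$ outside $N\cup-N$, is at least $U$ on $N$, and solves \eqref{eq:ric} along orbit segments contained in $N$. If $U\leq u$, then $U^N\leq u$ on $N$.
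\end{lemma}

\begin{proof}
Put $U'=U$ outside $N$, and for $v\in N$ put
\[
U'(v)=\sup\{\Phi_\tau(\phi_{-\tau}v,U(\phi_{-\tau}v)) : \tau\geq 0,\ \phi_{[-\tau,0]}v\subset N\}.
\]
This is bounded. A segment competing for $U'(\phi_\tau v)$ either starts before $v$, and then its first part competes for $U'(v)$, or starts after $v$, and then we use that $U$ is a subsolution. So $U'$ is a subsolution, with equality along segments in $N$. Now let $U^N(v)=-U'(-v)$ on $-N$, and $U^N=U'$ elsewhere. As $N$ and $-N$ are at positive distance, $U^N$ agrees on each short segment with $U'$ or with its time reversal.
\end{proof}

A closed disc $B\subset M$ will be called \emph{convex} if its boundary is strictly convex and the geodesics in it have bounded length. Let $E_B$ be the set of unit vectors not based in its interior. For a chord of $B$, we write $z$ for the initial vector, $z'$ for the final vector and $L$ for the length.

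\begin{lemma}\label{lem:fill}
Let $B$ be convex and let $U$ be a barrier on $E_B$. Let $F\leq U$ be a bounded function on the inward vectors along $\partial B$, such that on every chord
\begin{equation}\label{eq:margin}
D(z):=\Phi_L(z,F(z))+F(-z')\geq0.
\end{equation}
Then $U$ extends to a barrier on $T^1M$. If $F$ is smooth, the extension is smooth over the interior of $B$, where it satisfies $\dot U+U^2+K\leq-C^{-1}D$ with $C$ locally bounded.
\end{lemma}

\begin{proof}
On a chord, let $a_0$ be the solution starting at $F(z)$ and $a_1$ the solution ending at $-F(-z')$. Both are defined on the whole chord. They satisfy $a_1\leq a_0$ and are uniformly bounded. With $\theta=\tau/L$, put $U=(1-\theta)a_0+\theta a_1$. This is odd under reversal, and
\[
\dot U+U^2+K=-(a_0-a_1)/L-\theta(1-\theta)(a_0-a_1)^2.
\]
Here $a_0-a_1$ is comparable to $D(z)$. At both ends of the chord, $U$ can only jump downwards.
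\end{proof}

\subsection{The collar}

Fix a hyperbolic metric on $M$ and a simple closed geodesic $c$ of length $\ell$. Take two lifts of $c$ bounding the same component of the preimage of $M\setminus c$, and join their repelling endpoints. This gives a geodesic $\gamma_0$ in $M$, disjoint from $c$, with $\pm\dot\gamma_0\subset W^u(c)$. Choose the origin on $\gamma_0$ and a small $R$ so that the disc $B_0=\overline B(\gamma_0(0),R)$ misses $c$ and meets $\gamma_0$ only at times in $[-R,R]$. Put $w_+=\dot\gamma_0(-R)$ and $w_-=-\dot\gamma_0(R)$.

In horocyclic coordinates based at the repelling endpoint of a lift of $c$, the metric is $dt^2+e^{2t}d\bar x^2$. Set $X=e^t\bar x$. Then $(t \bmod \ell,X)$ are coordinates near $c=\{X=0\}$. We replace the metric there by
\[
g_1=dt^2+m(X)^{-1}(dX-X\,dt)^2,\qquad m=1-\mu X^2\chi(X).
\]
The cut-off $\chi$ equals $1$ near $0$. It is supported in a collar which misses $B_0$ and meets $\gamma_0$ only in its two terminal spirals. The constant $\mu>0$ is so small that $g_1$ has negative curvature. All later changes of metric take place inside $B_0$.

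Let $P$ be the momentum dual to $X$. Taking $t$ as time, the geodesics with $\dot t>0$ follow the Hamiltonian
\[
h(X,P)=XP-\sqrt{1-m(X)P^2}.
\]
The curves with $P=0$ do not depend on $m$, so $\gamma_0$ is still a geodesic, and $w_\pm\in W^u(c)$.

In the symplectic variables $X_1=X+(1-\sqrt{1-P^2})/P$ and $P$, we have
\[
h=-1+X_1P-\tfrac\mu2(X_1-P/2)^2P^2+O(6).
\]
The Birkhoff normal form is thus $-1+I-\frac\mu2I^2+\cdots$. By the isochore Morse lemma \cite{CV79}, a smooth function of two variables with a non-degenerate saddle is a function of $I=xy$ in suitable smooth symplectic coordinates $(x,y)$. We take their linear part to be $(X+P/2,P)$. The flow becomes
\begin{equation}\label{eq:normal}
\frac{dx}{dt}=\omega(I)x,\qquad \frac{dy}{dt}=-\omega(I)y,
\end{equation}
where $\omega(0)=1$, and $\kappa:=-\omega'$ satisfies $\kappa(0)=\mu>0$.

Let $Q_\epsilon=\{|x|,|y|\leq\epsilon\}\subset T^1M$. A line can be described by $a$, by $P'=dP/dX$, or by $\sigma=dy/dx$. The slope $P'$ is an increasing affine function of $a$. On $c$, one has $P'=a-1$ and $\sigma=2(a-1)/(a+1)$. We fix $\epsilon_0$ so small that on $Q_{\epsilon_0}$:
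\begin{itemize}
\item $a\mapsto\sigma$ maps $[-1/8,\infty)$ increasingly into $(-3,3)$, with $0$ in the interior of its image;
\item $a\geq-1/8$ implies $P'\geq-5/4$, and $a\geq-1/2$ implies $P'\geq-7/4$;
\item the stable curve $\{x=0\}$ has slope $P'<-15/8$.
\end{itemize}
We set $\Sigma=Q_{\epsilon_0}\cap\{t=0\}$.

\begin{lemma}\label{lem:convex}
Let $\epsilon\leq\epsilon_0$. There is a function $S(x,y)$, defined for $|x|\leq\epsilon$ and small $|y|$, and $C^1$ in $y$, such that
\[
S(x,0)=\partial_yS(x,0)=0,\qquad \partial_y^2S=2\mu\log(1/|y|)+O(1),
\]
and with the following property. If $a\geq0$ is a function on $Q_\epsilon$ solving \eqref{eq:ric} along orbit segments, then its slope satisfies, for small $|y|$,
\[
0\leq S\leq\sigma\leq Cy^2\log(1/|y|).
\]
\end{lemma}

\begin{proof}
Linearizing \eqref{eq:normal} gives $d\sigma/dt=-2\omega\sigma+\kappa(y+x\sigma)^2$. For $y\neq0$, this is solved by
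\begin{equation}\label{eq:nu}
\sigma=\frac{y^2\nu}{1-I\nu},\qquad \frac{d\nu}{dt}=\kappa(I).
\end{equation}
The orbit of $(x,y)$ entered $Q_\epsilon$ through $|y|=\epsilon$ a time $\omega^{-1}\log(\epsilon/|y|)$ earlier. If its slope was then $\sigma_0\in[-3,3]$, it now has
\[
\nu=\frac{\sigma_0}{\epsilon^2+I\sigma_0}+\frac{\kappa(I)}{\omega(I)}\log\frac{\epsilon}{|y|}.
\]
For small $|y|$, the product $I\nu$ is small all along the segment. So the slope is $\mu y^2\log(1/|y|)+y^2\mathcal R$, where $\mathcal R$ and its derivatives under $y\partial_y$ are bounded. Let $S$ be the function obtained with $\sigma_0=-3$. The inequalities follow by comparison with $\sigma_0=\pm3$. On $\{y=0\}$, the only solution which is bounded in the past is $\sigma=0$.
\end{proof}

\subsection{A first tangency}

The function $0$ is a barrier for $g_1$. The union $Z$ of $c$ and of the past orbits of $w_\pm$ is compact, and disjoint from $-Z$. Lemma \ref{lem:raise}, with a thin compact neighborhood $N$ of $Z$ in $E_{B_0}$, gives a barrier $0^N$ on $E_{B_0}$. It is non-negative near $c$ and on inward vectors.

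We claim that $0^N\geq1-C\,d(\cdot,w_\pm)^2$ on the inward vectors near $w_\pm$. By lemma \ref{lem:convex}, $0^N$ dominates the transport of the line field $\sigma=0$ from the vicinity of $c$, so it suffices to estimate that transport. Write $y=P\,y_1(X)+O(P^2)$. Since $dy/dt=-y+O(y^2)$ and $dP/dt=-P+O(P^2)$, the function $y_1$ is constant. So $\sigma=0$ means $P'=O(P^2)$. As $\partial_X^2h=O(P^2)$, this bound persists along $\gamma_0$ up to $\partial B_0$. There the metric is hyperbolic, and $P'=0$ is the line of the Killing field $\partial_{\bar x}$, for which $a=(1-P^2)^{-1/2}$. This proves the claim.

Multiplying by a cut-off, we get a smooth function $F$ on inward vectors, with $0\leq F\leq 0^N$ and $F=1-C\,d(\cdot,w_\pm)^2$ near $w_\pm$.

\begin{lemma}\label{lem:lens}
There is a metric $g_0$, equal to $g_1$ outside a compact subset of the interior of $B_0$, for which $B_0$ is convex, $\gamma_0$ is a geodesic, and the function $D$ of \eqref{eq:margin} is positive except for non-degenerate zeros at $w_\pm$.
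\end{lemma}

\begin{proof}
In Fermi coordinates along $\gamma_0$, the metric on $B_0$ is $dr^2+\cosh^2r\,d\zeta^2$. Let $\alpha(\zeta)$ be smooth, odd, non-increasing, and equal to $1$ for $\zeta\leq-R/2$. Put $q=1-\alpha^2-\alpha'\geq0$. Let $\psi$ be smooth, even and supported in $[-1,1]$, with $\psi(0)=0$, $\psi''(0)=1$, and $\psi''(\rho)\leq1-\rho^2/C$ on $[-1,1]$. For small $\eta>0$, define
\[
g_0=dr^2+G^2d\zeta^2,\qquad G=\cosh r-q(\zeta)\eta^2\psi(r/\eta).
\]
This tends to $g_1$ in $C^1$ as $\eta\to0$, so $B_0$ remains convex. Below, $C$ is independent of $\eta$ and of the parameters $A,\delta$. The curvature is bounded, and
\begin{equation}\label{eq:K}
K=-1+\frac{q\,(\psi''-\eta^2\psi)}{G}\leq-1+q-C^{-1}q\min(1,r^2/\eta^2).
\end{equation}
Along a geodesic, $\ddot r=(1-\dot r^2)G_r/G$, so $|\ddot r|\leq C|r|$. Hence $(r^2+\dot r^2)^{1/2}$ stays comparable to its initial value $e$ on each chord.

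Consider first the chords with $e\leq\delta$. By symmetry we may assume $\dot\zeta>0$, and then $\dot\zeta=1+O(e^2)$. There is a time interval $\mathcal I$ of length at least $1/C$ on which $q\geq1/C$ and $|r|\geq e/C$. Let $a$ be the solution starting at $F(z)$, and let $\varphi=a-\alpha(\zeta)$. Given a large $A$, \eqref{eq:K} shows that for $\delta$ and $\eta$ small enough,
\[
\dot\varphi\geq-2\alpha\varphi-\varphi^2-Ce^2+Ae^2\,\mathbf 1_{\mathcal I},\qquad \varphi(0)\geq-Ce^2.
\]
The solution of the corresponding equalities is $O(Ae^2)$, and its final value is at least $(A/C-C-CA^2\delta^2)e^2$. Also $F(-z')\geq1-Ce^2$. Choosing $A$ large and then $\delta$ small, we get $D\geq e^2$ for all small $\eta$. For $e=0$ we have $a=\alpha$, so $D=0$.

Now let $e>\delta$. On a chord that misses the perturbed region, $K=-1$ and $F\geq0$, so $D>0$. Any other chord reaches that region with $a\geq\tanh(R/3)$. While $|r|\leq\eta$ we have $|\dot r|\geq\delta/C$, and the number of such visits is bounded since $|\ddot r|\leq C|r|$. So $K=-1$ except during a time $O(\eta/\delta)$. For small $\eta$, $a$ stays positive, and again $D>0$.
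\end{proof}

Let $U_0$ be the barrier for $g_0$ given by lemma \ref{lem:fill}. It is smooth over the interior of $B_0$. There, $\dot U_0+U_0^2+K$ is negative off $\pm\dot\gamma_0$, and locally bounded above by a negative multiple of the squared distance to $\pm\dot\gamma_0$. Since $u(w_\pm)=1=F(w_\pm)$, we have $s=U_0=u$ on $\dot\gamma_0([-R,R])$.

For a barrier $U$ and $\delta>0$, let $\beta_U(\delta)$ be the Lebesgue measure of the projection to the $X$-axis of
\[
\overline{\{z\in\Sigma:U(z)<0\}}\cap\{|x|<\delta\}.
\]
We define $\cC$ as the class of smooth metrics $g$, equal to $g_1$ outside $B_0$, that have a barrier $U$ on $T^1M$ satisfying the following.
\begin{enumerate}
\item[(C1)] $U\geq0$ in a neighborhood of the orbit $c$.
\item[(C2)] $\sup_{\delta>0}\beta_U(\delta)/\delta<1$.
\item[(C3)] There is $\zeta\in(-R,R)$ such that $g=g_0$ near $\gamma_0([\zeta,\infty))$, and $U=U_0$ over a neighborhood of $\gamma_0(\zeta)$. Moreover, $w=\dot\gamma_0(\zeta)$ lies in $W^u(c)$ for $g$, and $u_g(w)=U_0(w)$.
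\end{enumerate}
In (C3) we also have $s_g(w)=U_0(w)$, because $s$ depends only on the future. The past of $w$ may be quite different from that of $\gamma_0$.

The metric $g_0$ belongs to $\cC$, provided $N$ was thin enough. Only (C2) needs a comment. The set $-Z$ accumulates only on $-c$, and its orbits converge to $-c$ in the future. So it meets $\Sigma$ in finitely many points, none of them on $\{x=0\}$. A thin neighborhood of these points contributes arbitrarily little to the supremum.

\subsection{Moving the tangency}

We need to prescribe the $1$-jet of a transported line field. Such jets form a five-dimensional manifold, with coordinates the base point, the value and the differential.

\begin{lemma}\label{lem:jets}
Let $B$ be a convex disc, and $z$ the initial vector of a chord without conjugate points. Let $j_n\to j$ be $1$-jets of line fields on the inward vectors, with $j$ based at $z$. There are metrics $g_n\to g$ in $C^\infty$, equal to $g$ outside a fixed compact subset of the interior of $B$, such that for large $n$ the $g_n$-transport of $j_n$ across $B$ is the $g$-transport of $j$.
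\end{lemma}

\begin{proof}
By the implicit function theorem, it suffices to find a finite-dimensional family of perturbations on which the transport of $j$ is a submersion.

Write $g=dr^2+G^2d\zeta^2$ near a piece of the chord. With $\zeta$ as time and $p$ dual to $r$, the Hamiltonian is $-G\sqrt{1-p^2}$. Add $\lambda\,\vartheta(\zeta)r^i$ to $G$, cut off away from the chord, where $\vartheta$ has compact support and $i\in\{1,2,3\}$. The $\lambda$-derivative of the Poincar\'e map, pulled back to the entrance, is the Hamiltonian field of
\[
H=-\int\vartheta(\zeta)\,l_\zeta^{\,i}\,d\zeta+O(i+1).
\]
Here $l_\zeta$ is the linearization of $r(\zeta)$ as a function of the initial vector. These linear forms are pairwise independent, so the leading term of $H$ can be any form of degree $i$.

Choose linear symplectic coordinates $(r,p)$ in which the line of $j$ is $dp=0$. For $i=1$, the base point moves arbitrarily. For $i=2$, it is fixed and the slope varies by $-H_{rr}$. For $i=3$, both are fixed and the differential of the slope varies by $-dH_{rr}$. These variations span all five directions.
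\end{proof}

\begin{proof}[Proof of proposition \ref{prop:move}]
Let $g$, $U$, $w$ be as in the definition of $\cC$, and let $v$ be homoclinic.

\emph{Choice of a disc.} The orbits of $\pm w$ converge to $-c$ in the future, so they differ from that of $v$. The geodesic of $v$ and the past of $w$ spend a finite time in $B_0$, so they cross $\gamma_0$ there at finitely many points. Hence we can choose $\zeta<\zeta'<\zeta''$ close to $\zeta$, and a small convex disc $B$ centered at $\gamma_0(\zeta')$, with these properties:
\begin{itemize}
\item $g=g_0$ and $U=U_0$ near $B$ and near $\gamma_0(\zeta'')\notin B$;
\item the geodesic of $v$ misses $B$ and $\gamma_0(\zeta'')$;
\item the geodesic of $w$ passes only once through $B$, and only once through $\gamma_0(\zeta'')$.
\end{itemize}
Let $w^{in}$ and $w^{out}$ be its vectors at the entrance and exit of $B$. Let $Z$ be the union of $c$, of the orbit of $v$, and of the past of $w^{in}$. It is compact. It is disjoint from $-Z$, since no orbit is its own reverse.

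Take a thin compact neighborhood $N$ of $Z$ in $E_B$. Then $U^N\geq U_0$ on inward vectors, and $U^N=U_0$ over a neighborhood of $\gamma_0(\zeta'')$. Also $U^N$ satisfies (C1), and it satisfies (C2) by the argument given for $g_0$. Fix $\epsilon\leq\epsilon_0$ such that $Q_\epsilon\subset N$ and $U\geq0$ on $Q_\epsilon$. Lemma \ref{lem:convex} applies on $Q_\epsilon$ to $U^N$ and to $u$. We denote their slopes on $\Sigma$ by $\sigma^N\leq\sigma^u$.

The past of $w$ meets $\Sigma$ at a point $(x_1,0)$ with $0<|x_1|<\epsilon$. Let $\mathcal J$ be a small interval around $x_1$.

\emph{A non-degenerate margin.} Transport the line field $\sigma=\Lambda y^2$ from a neighborhood of $(x_1,0)$ to the exit of $B$, and subtract $U_0$. Call the result $D_\Lambda$. It is smooth, and vanishes at $w^{out}$ by (C3). By lemma \ref{lem:convex}, $D_0=u-U_0+o(|y|)$. Since $u\geq U_0$ there, the differential of $D_0$ vanishes at $w^{out}$.

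On the orbits issued from $y=0$, the transported field is $u$. It is at least $U_0$ at the entrance of $B$, and the strict inequality satisfied by $U_0$ in $B$ gives $D_0\geq(x-x_1)^2/C$ on these orbits. Finally, up to third order, $D_\Lambda-D_0$ is a fixed positive multiple of $\Lambda y^2$. We fix $\Lambda$ so large that $D_\Lambda$ has positive definite Hessian at $w^{out}$.

\emph{Waiting near $c$.} The future of $v$ meets $\Sigma$ at a point $v_0=(0,y_0)$ with $0<|y_0|<\epsilon$. Transport the field $\sigma=0$ along the orbit of $v$, from near a point of its past in $\{y=0\}$ to near $v_0$. Its value at $v_0$ is $u(v_0)\geq0$. So we obtain a smooth slope function $W\leq\sigma^N$ near $v_0$. We also obtain a curve $y=f(x)$ through $v_0$, contained in $W^u(c)$, on which $W=\sigma^u$. Fix a small $\rho>0$, and put
\[
W_1=W-A\,(y-f(x))^2,
\]
with $A$ so large that $W_1(0,y_0\pm\rho)<-3$.

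Let $S_n$ be the transport of $W_1$ by the flow \eqref{eq:normal} during the time $n\ell$. We consider it for $x\in\mathcal J$ and $|Y-y_0|\leq\rho$, where $Y=e^{n\ell}y$. The orbit segments involved lie in $Q_\epsilon$, so $S_n\leq\sigma^N$. The preimage of $(x,y)$ is
\[
\big(xe^{-n\ell\omega(I)},\,Ye^{n\ell(\omega(I)-1)}\big),\qquad I=e^{-n\ell}xY,
\]
and this tends to $(0,Y)$ in $C^\infty$. By \eqref{eq:nu},
\begin{equation}\label{eq:Sn}
S_n=e^{-2n\ell}\big(\mu n\ell\,Y^2+\mathcal R_n(x,Y)\big),
\end{equation}
with $\mathcal R_n$ bounded in $C^\infty$. In particular, $\partial_y^2S_n=2\mu n\ell+O(1)$. The curve $y=f(x)$ is carried to a curve $y=y_n(x)$, with $e^{n\ell}y_n\to y_0$ in $C^\infty(\mathcal J)$. On this curve, $S_n=\sigma^u\geq S$.

A slope that starts at $-3$ stays at least $-3$, because $d\sigma/dt\geq-2\omega\sigma$. The choice of $A$ therefore gives $S_n<S$ near $Y=y_0\pm\rho$ for large $n$. We extend $\max(S,S_n)$ by $S$ outside the domain of $S_n$. By lemma \ref{lem:convex} and \eqref{eq:Sn}, there is $\epsilon_1>0$, \emph{independent of $n$}, such that for large $n$
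\[
y\longmapsto\max(S,S_n)-\Lambda y^2\quad\text{is convex on }(-\epsilon_1,\epsilon_1).
\]
Taking its supporting line at $y_n=y_n(x)$, we find that
\[
V_n:=S_n(x,y_n)+\partial_yS_n(x,y_n)(y-y_n)+\Lambda(y-y_n)^2\leq\sigma^N
\]
on the fixed set $\mathcal J\times(-\epsilon_1,\epsilon_1)$. By \eqref{eq:Sn}, $V_n\to\Lambda y^2$ in $C^\infty$. Moreover, $w_n=(x_1,y_n(x_1))$ lies in $W^u(c)$, its past stays in $N$, and $V_n(w_n)$ is the slope of $W^u(c)$.

\emph{The perturbation.} Transport $V_n$, inside $N$, to a fixed small neighborhood $\Omega$ of $w^{in}$ in the inward vectors. This gives functions $F_n\leq U^N$ on $\Omega$, which converge in $C^\infty$ to the transport of $\Lambda y^2$. Set $F_n=U_0$ on the other inward vectors.

By lemma \ref{lem:jets}, there are perturbations $g_n\to g$ inside $B$ for which the orbit of $w_n$ leaves $B$ at $w^{out}$, and the transport of $F_n$ has the same $1$-jet as $U_0$ there. The difference of these two functions converges to $D_\Lambda$ in $C^2$. It is therefore non-negative on a fixed neighborhood of $w^{out}$.

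If $\Omega$ was small enough, this proves \eqref{eq:margin} for the chords starting in $\Omega$, and by time reversal for the opposite chords. On chords that miss the support of the perturbation, \eqref{eq:margin} holds because $U_0$ is a barrier. The remaining chords lie in a compact family on which the inequality is strict for $g$, so it holds for $g_n$ when $n$ is large. By lemma \ref{lem:fill}, $U^N$ extends to a barrier for $g_n$.

For $g_n$, the orbit of $w_n$ lies in $W^u(c)$, and continues after $B$ along $\gamma_0$ with $u=U_0=s$. So (C3) holds at $\zeta''$, and $g_n\in\cC$. Furthermore $s_{g_n}=u_{g_n}$ along this whole orbit. Its past is unperturbed, and passes through points of the curve $y=f(x)$ that tend to $v_0$. On this curve $u$ has the smooth slope $W$. Flowing these points back by a fixed time gives the vectors $v_n$.
\end{proof}

\subsection{End of the proof}

We recall the classical picture for a closed surface of genus at least two without conjugate points; see \cite{Mor24,Gre54,Ebe72}, or \cite[section 2]{CKW21}. Each geodesic of $\wM$ stays at bounded distance from a hyperbolic geodesic, with a bound that is locally uniform in $g$. For $p\in\wM$ and $\xi\in\partial\wM$, exactly one unit vector $V_g(p,\xi)$ at $p$ points to $\xi$. It follows that $V$ is continuous in $(g,p,\xi)$. It also follows that $-\nabla d(\cdot,p')$ converges locally uniformly to $V_g(\cdot,\xi)=-\nabla b_\xi$, when $p'$ tends to $\xi$ along a ray.

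Suppose that, over an arc of a lift of $\{t=0\}$, the field $V_g(\cdot,\xi)$ takes its values in the interior of $\Sigma$. It is then the graph of a function $P_{g,\xi}(X)$. We have:
\begin{equation}\label{eq:chords}
\begin{gathered}
\text{near a point of this graph where $s>-1/8$ (resp.\ $s>-1/2$),}\\
\text{its secants have slope at least $-5/4$ (resp.\ $-7/4$).}
\end{gathered}
\end{equation}
Indeed, some $s_T$ satisfies the same inequality on a neighborhood in $T^1M$. The graphs of $-\nabla d(\cdot,p')$ have tangent lines $s_{T'}\geq s_T$, and they converge uniformly. In the same way, the secants of a graph of $-V_g(\cdot,\xi)$ have slope at least $-5/4$ in any open part of $\Sigma$ where $u\geq0$.

Let $\Xi\subset\partial\wM$ be the set of attracting endpoints of lifts of $c$. It is dense.

\begin{lemma}\label{lem:dense}
Let $g\in\cC$. Every geodesic ending in $\Xi$ lies in $W^s(c)$. Every arc in $W^s(c)$ transverse to the flow contains a homoclinic vector.
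\end{lemma}

\begin{proof}
Let $\tilde c$ be a lift of $c$, with endpoints $\xi^\pm$ and deck translation $\mathcal T$. On either side of $\tilde c$, take a geodesic $\gamma$ of its local stable manifold. Its backward endpoint is not $\xi^-$: otherwise, by uniqueness of $V_g(\cdot,\xi^-)$, it would also lie in the local unstable manifold. So both endpoints of $\mathcal T^n\gamma$ tend to $\xi^+$. Distinct geodesics ending at $\xi^+$ are disjoint. Hence each of them lies between $\tilde c$ and some such $\mathcal T^n\gamma$, and so converges to $\tilde c$. By uniqueness again, it lies in $W^s(c)$. The same argument applies to $\xi^-$ and $W^u(c)$.

For the second claim, flow the arc into $\Sigma\cap\{x=0\}$, so close to $c$ that $u\geq0$ around it. Its slope is less than $-15/8$, so it is not a graph of $-V_g(\cdot,\xi)$ for any $\xi$. The backward endpoint is therefore a non-constant continuous function on the arc. It must take infinitely many values that are repelling endpoints of lifts of $c$.
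\end{proof}

Let $\mathcal X$ be the closure of $\cC$ in the space of $C^\infty$ metrics. It is a Polish space. Its elements equal $g_1$ outside $B_0$, and they have no conjugate points, since that is a closed condition. Fix a ball $O\subset\wM$.

\begin{lemma}\label{lem:baire}
For $(g,\xi)$ in a residual subset of $\mathcal X\times\partial\wM$, the function $b_\xi$ is not $C^2$ on $O$, and $s(V_g(\cdot,\xi))$ is not continuous on $O$.
\end{lemma}

\begin{proof}
It suffices to show that every non-empty open set contains a non-empty open set $\mathcal U$ in which the conclusion is residual.

Pick in the given set a pair $(g_*,\xi_*)\in\cC\times\Xi$. The geodesics from $O$ to $\xi_*$ lie in $W^s(c)$. So there is a compact arc $\mathcal A$ in a lift of $\{t=0\}$ over which $V_{g_*}(\cdot,\xi_*)$ lies in $\{x=0\}$ and in the interior of $\Sigma$, and all of whose geodesics have passed through $O$. We measure lengths on $\mathcal A$ with the coordinate $X$.

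Near $g_*$ we have $s\geq-k$, so on $\Sigma$ the line $s$ has slope $P'\geq-C_0$ for some $C_0>0$. Fix $\delta<|\mathcal A|/(8C_0)$. Let $\mathcal U$ be a neighborhood of $(g_*,\xi_*)$ in which this bound holds, and in which:
\begin{itemize}
\item the geodesics through $\mathcal A$ that end at $\xi$ meet $O$;
\item the graph of $P_{g,\xi}$ over $\mathcal A$ lies in the interior of $\Sigma$ and in $\{|x|<\delta\}$;
\item its secant over $\mathcal A$ has slope less than $-15/8$.
\end{itemize}
Let $\mathcal U_i$ be the set of $(g,\xi)\in\mathcal U$ for which some subarc of $\mathcal A$ of length less than $1/i$ has secant slope less than $-7/4$, and contains an interior point where $s(V_g(\cdot,\xi))>-1/8$. This set is open, because $s=\sup_Ts_T$ is lower semicontinuous in the metric and the vector.

To see that it is dense, take $(g,\xi)\in\mathcal U\cap(\cC\times\Xi)$, with barrier $U$. By lemma \ref{lem:dense}, the graph of $P_{g,\xi}$ lies in $W^s(c)$. It is thus smooth, with tangent line $s$. Its slope is at least $-C_0$ and has mean less than $-15/8$. So the slope is less than $-7/4$ on an open set of measure at least $|\mathcal A|/(8C_0)>\delta$. By (C2), this set contains an interval over which $U\geq0$ on the graph.

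Shrink this interval to length less than $1/i$. By lemma \ref{lem:dense}, there is a homoclinic vector $v$ on the graph over its interior, and $u(v)\geq0$. Proposition \ref{prop:move} gives $g_n\to g$ and $v_n\to v$, with $s_{g_n}(v_n)>-1/8$ for large $n$. After a small shift along the flow, we may assume $v_n\in\Sigma$. The forward endpoints $\xi_n$ of $v_n$ tend to $\xi$, and the secant slope over our interval remains less than $-7/4$. So $(g_n,\xi_n)\in\mathcal U_i$.

Finally, let $(g,\xi)\in\bigcap_i\mathcal U_i$. Along a subsequence, the subarcs converge to a point of $\mathcal A$. By \eqref{eq:chords}, every neighborhood of that point contains secants of slope less than $-7/4$ and secants of slope at least $-5/4$. So the graph over $\mathcal A$ is not a $C^1$ curve. Again by \eqref{eq:chords}, every such neighborhood contains points with $s\leq-1/2$ and points with $s>-1/8$. So $s$ is not continuous on the graph.

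Now this graph is obtained from that of $V_g(\cdot,\xi)$ over $O$ by the geodesic flow, which is smooth and transports $s$. It would thus be a $C^1$ curve if $b_\xi$ were $C^2$ on $O$, and $s$ would be continuous on it if it were continuous over $O$.
\end{proof}

We intersect the residual sets of lemma \ref{lem:baire} over a countable basis of balls $O$. By the Kuratowski--Ulam theorem, for a residual set of $g\in\mathcal X$, the conclusion holds for every $O$ and for a residual set of $\xi$. Since $b_\xi$ is, up to a constant, the signed distance to each of its level sets, it would be $C^2$ near any $C^2$ arc of a horocycle. This proves theorem \ref{thm:new}. \qed

\end{document}
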